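\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fr}{\overline{\mathbb{F}}_r}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\rk}{rk}
\newcommand{\head}[1]{\vspace{0.8cm}\noindent{\large\bf #1}\vspace{0.3cm}\par\noindent}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1:} {\it #2}\medskip\par}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\eop}{\hfill$\square$\medskip\par}

\begin{document}
\begin{center}
{\Large\bf Lower bounds for the factors of a Jacobian with group action}
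\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Each irreducible representation of a finite group acting on a curve determines a factor of the Jacobian. We work in any characteristic $p\ge 0$ and allow arbitrary wild ramification. Suppose that the image of the representation has a composition factor $S$ of Lie type in characteristic different from $p$. We show that, with finitely many exceptions for $S$, the factor is nonzero. Its dimension is at least $d(S)^{1-o(1)}$, where $d(S)$ is the least degree of a finite complex linear group with composition factor $S$. The same bound holds for the first cohomology of every irreducible $\ell$-adic local system on a curve whose monodromy group has $S$ as a composition factor of its group of components. Permutation representations give, as a special case, Guralnick's conjecture on coverings in positive characteristic.
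\end{abstract}

\head{Introduction}
Suppose a finite group $G$ acts faithfully on a smooth connected projective curve $X$ over an algebraically closed field $k$ of characteristic $p\geq 0$, and put $Y=X/G$. Lange and Recillas [LR] attach to every irreducible $\Q$-representation $W$ of $G$ an abelian variety $B_W$, the image of a primitive idempotent of $\Q[G]$, such that
$$
JX\sim \prod_W B_W^{\,n_W}. \eqno(1)
$$
They work over $\C$, but the construction makes sense over $k$. Let $V$ be an irreducible constituent of $W\otimes\C$ and $\mu(V)$ its multiplicity in $H^1(X)$. Then $2\dim B_W$ is $\mu(V)$ times the length of $W\otimes\C$. In particular
$$
2\dim B_W\ \geq\ \mu(V). \eqno(2)
$$

The first question raised in [LR] is which of the $B_W$ are nonzero. It is shown there that all of them are if $g_Y\ge2$. For $Y=\mathbb P^1$ the formulas of Chevalley--Weil [CW] and Rojas [Ro] compute $\mu(V)$ in any given complex example, but they do not tell us for which groups it can be small. The best studied instance concerns permutation representations. Guralnick and Thompson [GT] conjectured that only finitely many nonabelian simple groups, apart from alternating ones, are composition factors of monodromy groups of complex coverings of a given genus. The proof was completed by Frohardt and Magaard [FM]. Guralnick [G] conjectured the same in characteristic $p$, with the groups of Lie type in characteristic $p$ as further exceptions, and settled the case of a fixed Lie type. Related results for representations of bounded dimension are due to Cadoret and Tamagawa [CT]. For hypergeometric sheaves with finite almost quasisimple monodromy of Lie type, Katz and Tiep [KT] proved that the characteristic of the group is $p$, up to small exceptions.

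We prove a theorem of this kind for every single factor in (1). For a finite simple group $S$ let $d(S)$ be the least $D$ such that $S$ is a composition factor of a finite subgroup of $\GL_D(\C)$. Put
$$
\Psi(D)=D\,\exp\bigl(-C(\log\log D)^2\bigr)
$$
with a suitable absolute constant $C$. Let $S$ be of Lie type in characteristic $\ne p$, of order larger than an absolute constant. Theorem 4.2 says that {\it if $S$ is a composition factor of $G/\ker V$, then}
$$
2\dim B_W\ \ge\ \mu(V)\ \ge\ \Psi(d(S)), \eqno(3)
$$
{\it and $\mu(V)\ge\Psi(\dim V)$ if $V$ is primitive.} Nothing is assumed about $G$, about $Y$ or about the ramification, and the constants do not depend on $p$. Thus if $\dim B_W$ is bounded, every nonabelian composition factor of $G/\ker W$ is alternating, of Lie type in characteristic $p$, or of bounded order. Theorem 4.4 extends (3) to irreducible local systems with infinite monodromy.

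A bound for the genus of $X/H$ is a bound for all the factors occurring in one permutation representation. A bound for one factor is a much weaker hypothesis, since every permutation representation containing $V$ may contain other constituents with large factors. So (3) contains the conjecture of Guralnick (Corollary 4.3), but is not a formal consequence of it.

The proof compares $V$ with the small modules of $S$ in its own characteristic. In the tame case this idea goes back to the use of Scott's inequality [Sc] in [FM]. With wild ramification there is no Hurwitz bound to start from. In Section 2 we use tensor powers of the natural module, of logarithmically growing degree, to prove such a bound for $S$. We also show that elements close to the identity carry at most about $2g_X-2$ fixed points in total. In Section 3 we deduce from the character bound of Larsen and Tiep [LT] that on all other elements a primitive character is negligible. Section 4 combines the two statements, and Section 5 contains examples. We do not classify the small factors belonging to the two exceptional families of groups. Nor do we study further splittings of the $B_W$, so the questions of Ekedahl and Serre [ES] remain open.

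Throughout, $S$ is a finite simple group of Lie type in characteristic $r\neq p$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line, and ``large'' means larger than an absolute constant. If $p=0$, a $p$-group is a trivial group. We use the classification of finite simple groups.

\head{1. Multiplicities and ramification}
Fix a prime $\ell\ne p$ and an isomorphism $\overline\Q_\ell\simeq\C$, and write $H^1(X)$ for $H^1(X,\overline\Q_\ell)$. An element $\sigma\ne1$ of $G$ has trace $2-L(\sigma)$ on $H^1(X)$, where $L(\sigma)\ge0$ counts its fixed points with multiplicity. Put
$$
w(\sigma)=\frac{L(\sigma)}{|G|},\qquad \ve=\frac{2g_X-2}{|G|}.
$$
For a class function $f$ define $h(f)=\langle f,H^1(X)\rangle-2\langle f,1\rangle$. Since $h(1)=2g_Y-2$,
$$
h(f)=\ve f(1)-\sum_{\sigma\ne1}w(\sigma)f(\sigma)
=(2g_Y-2)f(1)+\sum_{\sigma\neq1}w(\sigma)\bigl(f(1)-f(\sigma)\bigr). \eqno(1.1)
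$$
The following properties are immediate.
\begin{itemize}
\item If $V$ is irreducible and nontrivial with character $\chi$, then $\mu(V)=h(\chi)=h(\mathrm{Re}\,\chi)$.
\item $h$ is unchanged by induction from a subgroup, and by inflation from a quotient $G/N$ acting on $X/N$.
\item If $f\le f'$ are real and $f(1)=f'(1)$, then $h(f)\geq h(f')$.
\end{itemize}

For each branch point $y$ choose an inertia group $I_y$. It is a semidirect product of a normal $p$-group, the wild inertia group, and a cyclic group of order prime to $p$. Let $I_y^v$ be its filtration in the upper numbering, which is compatible with quotients ([Se], Chapter IV). We call $I_y$ and the $I_y^v$ the {\it ramification groups}. For a function $F$ of subgroups which vanishes on the trivial group we abbreviate
$$
\int F(H):=\sum_y\Bigl(F(I_y)+\int_0^\infty F(I_y^v)\,dv\Bigr).
$$
Counting fixed points fibre by fibre gives
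$$
\sum_{\sigma\ne1}w(\sigma)f(\sigma)=\int\frac1{|H|}\sum_{1\ne\sigma\in H}f(\sigma),
\qquad
\ve=2g_Y-2+\int\Bigl(1-\frac1{|H|}\Bigr). \eqno(1.2)
$$

\stat{Proposition 1.1}{Every nonzero finite dimensional $\Fr[G]$-module $U$ satisfies
$$
\int\Bigl(\frac{\dim U^H}{\dim U}-\frac1{|H|}\Bigr)\ \le\ \ve+\frac{\dim U^G+\dim (U^*)^G}{\dim U}.
$$}

\pf Regard $U$ as a local system on the complement of the branch points, and let $\mathcal U$ be its direct image on $Y$. As $r\ne p$, the Grothendieck--Ogg--Shafarevich formula [Ra] gives
$$
-\chi(Y,\mathcal U)=(2g_Y-2)\dim U+\int\bigl(\dim U-\dim U^H\bigr).
$$
The left side is at least $-h^0-h^2=-\dim U^G-\dim(U^*)^G$. Divide by $\dim U$ and subtract from the formula for $\ve$ in (1.2). \eop

Let $U$ be a module for an inertia group $I$ over $\C$ or $\Fr$. It is the direct sum of submodules of fixed {\it slope}, and for $v>0$ the space $U^{I^v}$ is the sum of the parts of slope $<v$. By the Hasse--Arf theorem {\it every slope is a rational number with denominator at most} $\dim U$ (see [K], Chapter 1).

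\stat{Lemma 1.2}{Let $m,s\geq 1$. A positive number obtained by subtracting at most $s$ reciprocals of positive integers from an element of $\frac1m\Z$ is at least $(2sm)^{-2^s}$.}

\pf If all the reciprocals are at most $1/(2sm)$, the number is at least $1/(2m)$. Otherwise absorb the largest one into the first term, whose denominator becomes at most $2sm^2$, and use induction on $s$. \eop

\head{2. A Hurwitz bound for groups of Lie type}
We say that $S$ has {\it large rank} if it is a classical group whose natural module $M$ has dimension $n\ge n_0$, and {\it small rank} otherwise. Here $n_0$ is a large absolute constant, and orthogonal groups of odd dimension in characteristic 2 are regarded as symplectic groups. For $\sigma\in\PGL(M)$ with lift $\hat\sigma$ put
$$
\nu(\sigma)=\frac1n\min_{z\in\Fr}\rk(\hat\sigma-z).
$$
This function is subadditive and does not increase on taking powers. In large rank, an automorphism of $S$ is called {\it small} if it lies in $\PGL(M)$ and has
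$$
\nu\le\delta:=(\log n)^{-2}.
$$
In small rank only the identity is called small. In this section $A$ is a group with $S\subset A\subset\Aut(S)\cap\PGL(M)$ in large rank, and $A=S$ in small rank.

\stat{Theorem 2.1}{Suppose $|S|$ is large and $A$ acts faithfully on $X$. Then
\begin{itemize}
\item[(a)] $\ve\ge\exp(-C(\log\log|S|)^2)$.
\item[(b)] In large rank, with $C$ independent of $n_0$,
$$\sum_{\sigma\ne1\ \mathrm{small}}w(\sigma)\le\Bigl(1+\frac C{\log n}\Bigr)\ve .$$
\end{itemize}}

The proof requires two lemmas on the case of large rank. Extend the scalars of $M$ to $\Fr$. For $H\subset A$ let $\tilde H$ be its preimage in $\SL_n(\Fr)$. The kernel of $\tilde H\to H$ has order prime to $r$. Put
$$
M_j=(M\otimes M^*)^{\otimes j},\qquad a_j(H)=n^{-2j}\dim M_j^H .
$$

The group $S$ contains an alternating group of degree at least $(n-2)/2$ which permutes a basis of $M$, with at most two natural orbits and at most two fixed points. (If there is a form, permute the hyperbolic pairs.) If $(8j)^{20}\le n$, this group has at most $(8j)^{2j}\le n^{j/10}$ orbits on $2j$-tuples of basis vectors. As $M_j$ is self-dual, Proposition 1.1 yields
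$$
\int\Bigl(a_j(H)-\frac1{|H|}\Bigr)\le\ve+2n^{-1.9j}\qquad\mbox{if }(8j)^{20}\le n. \eqno(2.1)
$$
We shall only use values $j\le C\log n$.

\stat{Lemma 2.2}{Let $H$ be a ramification group and $s(H)$ the number of its small elements, including $1$. Then
$$|H|\,a_j(H)\ge1\qquad\mbox{and}\qquad |H|\,a_j(H)\ge(1-9\delta)^{2j}s(H).$$}

\pf Write $H=P\rtimes T$ with $P$ a $p$-group and $T$ cyclic of order prime to $p$. Then $H=R\rtimes U$, where $U$ is the Sylow $r$-subgroup of $T$ and $|R|$ is prime to $r$. Lift $U$ to a unipotent subgroup of $\tilde H$. Its small elements form a subgroup $\langle u\rangle$, because the subgroups of $U$ are totally ordered. We have $\rk(u-1)\le\delta n$.

Let $\hat P$ be the Sylow $p$-subgroup of the nilpotent group $\tilde P$, and $Q=[\hat P,u]$. The group $\hat P\langle u\rangle$ is normal in $\tilde H$, and hence so are its characteristic subgroups $Q\langle u\rangle$ and $Q$. By coprimality $Q=[Q,u]$. We first prove an estimate of Hall--Higman type:
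$$
\dim M/M^Q\le 4\rk(u-1). \eqno(2.2)
$$
The element $u$ permutes the $Q$-isotypical components of $M$. On the sum over an orbit of length $>1$, the rank of $u-1$ is at least half the dimension. Consider now a nontrivial component which is stable under $u$, and let $\bar Q\neq1$ be the image of $Q$ on it. The centre $Z_1$ of $\bar Q$ consists of scalars. Since $\bar Q=[\bar Q,u]$, the group $\bar Q$ is nonabelian, so its second centre $Z_2$ is larger than $Z_1$.

If $u$ acted trivially on $Z_2/Z_1$, it would centralize $Z_2$ by coprimality. Then $[\bar Q,u]=\bar Q$ would centralize $Z_2$, which is false. So some commutator $x=[x',u]$ lies in $Z_2\setminus Z_1$. This $x$ is conjugate to a nontrivial scalar multiple of itself. Hence $\rk(x-1)$ is at least half the dimension of the component. On the component $\rk(x-1)\le2\rk(u-1)$, and (2.2) follows.

Put $M'=M^{Q\langle u\rangle}$ and $M''=(M^*)^{Q\langle u\rangle}$. Then $\dim M'\ge(1-5\delta)n$. On $M^Q$ the operator $u-1$ commutes with $\hat P$ and with the abelian group $\tilde T$, hence with $\tilde H$. Its kernel and cokernel are therefore isomorphic $\tilde R$-modules, which means that $M''\simeq (M')^*$ as $\tilde R$-modules.

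The $H$-submodule $(M'\otimes M'')^{\otimes j}$ of $M_j$ is thus fixed by $u$ and has Brauer character $|\beta'|^{2j}$ on $R$, where $\beta'$ is the Brauer character of $M'$. On its $R$-invariants a generator of $U$ has Jordan blocks of size at most $[U:\langle u\rangle]$. Consequently
$$
|H|\dim M_j^H\ \ge\ |\langle u\rangle|\sum_{x\in R}|\beta'(x)|^{2j}. \eqno(2.3)
$$
The argument also works with $u$ replaced by $1$. Then $M'=M$, and the term $x=1$ gives the first assertion.

Let $\sigma=xu'$ be small, with $x\in R$ and $u'\in U$. The $r$-part of $\sigma$ is conjugate to $u'$. Hence $u'\in\langle u\rangle$ and $\nu(x)\le2\delta$. For such an $x$ we have $|\beta'(x)|\ge\dim M'-4\delta n\ge(1-9\delta)n$. So (2.3) gives the second assertion. \eop

Now let $P$ be a wild inertia group. As $|\tilde P|$ is prime to $r$, its representations over $\Fr$ behave as over $\C$. If $\beta$ is the Brauer character of $M$, then $\vp=|\beta|^2/n^2$ is a function on $P$, and $a_j(H)$ is the mean of $\vp^j$ over $H$ for every $H\subset P$. Call $H$ {\it flat} if $\vp\le n^{-3/2}$ on $H\setminus\{1\}$. Put $b=\lceil2\log_2n\rceil$.

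\stat{Lemma 2.3}{Let $\Phi$ be a flat normal subgroup of $P$.
\begin{itemize}
\item[(a)] $|\Phi|\le n^b$.
\item[(b)] $P/\Phi$ acts faithfully on $M_{2b+2}^\Phi$.
\item[(c)] If $\Phi\subset H\subset P$ with $H/\Phi$ abelian, and $j$ is odd, then $a_j(H)\ge n^{-j-2b-1}$.
\end{itemize}}

\pf (a) Let $\tilde E$ be a maximal abelian normal subgroup of the nilpotent group $\tilde\Phi$. It is self-centralizing and contains the scalars $Z$ of $\tilde\Phi$. Put $E=\tilde E/Z$. The commutant of $\tilde E$ on $M$ has dimension at least $n$. So $n^{-1}\le a_1(E)\le|E|^{-1}+n^{-3/2}$, and $|E|\le2n$. The quotient $\Phi/E$ embeds in the group of automorphisms of $\tilde E$ which fix $Z$ pointwise. Hence
$$|\Phi|\le|E|\,|\Aut E|\,|\Hom(E,Z)|\le(2n)^{2+\log_22n}\le n^b .$$

By (a) we have $|\Phi|n^{-3b/2}<1$. So in a scalar product of characters involving $\vp^b$, the identity term dominates the others. It follows that $M_b$ contains every irreducible representation of $\Phi$, and that $M\otimes M_b$ contains every irreducible representation of $\tilde\Phi$ on which $Z$ acts as on $M$.

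(b) Let $H\supset\Phi$ be the kernel of the action of $P$. Since $M_{2b+2}=\End(M_{b+1})$, the groups $H$ and $\Phi$ have the same commutant on $M_{b+1}$. So distinct irreducible $H$-constituents of $M_{b+1}$ restrict to distinct irreducible representations of $\Phi$. Now $M_b$ is a summand of $M_{b+1}$ and already contains all of the latter. Hence $M_b$ and $M_{b+1}$ have the same $H$-constituents, and then so do all $M_j$ with $j\ge b$. As $M_1$ is faithful, these are all the irreducible representations of $H$. Summing the squares of their degrees gives $|H|=|\Phi|$.

(c) Two irreducible representations of $\tilde H$ with a common constituent on $\tilde\Phi$ differ by a character of $H/\Phi$. So every irreducible representation of $\tilde H$ on which $Z$ acts as on $M$ has degree at most $\dim(M\otimes M_b)=n^{2b+1}$. The module $M\otimes M_{(j-1)/2}$ therefore has length at least $n^{j-2b-1}$. Its commutant is $M_j^H$. \eop

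\noindent{\it Proof of Theorem 2.1:} The only finite nonabelian simple groups acting faithfully on a curve of genus $\le1$ are $A_5$ and the groups $\PSL_2(p^a)$. So $\ve>0$. For (a) we may assume $\ve<1$. Write (1.2) as
$$
\ve=2g_Y-2+\sum_y\Bigl(1-\frac1{|I_y|}+s_y\Bigr),\qquad s_y=\int_0^\infty\Bigl(1-\frac1{|I_y^v|}\Bigr)dv. \eqno(2.4)
$$
There are at most 5 branch points, and $s_y<3$, so all breaks of the filtrations are less than 6.

For $I_y=P\rtimes T$ put $\bar I_y=P\rtimes\bar T$, where $\bar T=T/C_T(P)$. This quotient of $I_y$ has the same filtration for $v>0$. Computing $s_y$ in its lower numbering shows that $|\bar I_y|\,s_y\in\Z$. The cyclic group $\bar T$ acts faithfully on the Frattini quotient of $P$, so $|\bar I_y|\le|P|^2$.

\smallskip
(a) {\it Small rank.} The group $S$ has a faithful module of bounded dimension over $\Fr$. Its restriction to $P$ lifts to a complex representation whose character is $\bar T$-invariant. From each $\bar T$-orbit of its irreducible constituents choose one, extend it to its stabilizer in $\bar I_y$ and induce to $\bar I_y$. The sum of these representations has bounded degree and is faithful on $P$. It is then faithful on $\bar I_y$, because $\bar T$ acts faithfully on $P$.

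By Jordan's theorem all irreducible complex representations of $\bar I_y$ have bounded degree. Each break is a slope of one of them. So all breaks lie in $\frac1m\Z$ for an absolute constant $m$. By (2.4), $\ve$ is an element of $\frac1m\Z$ minus at most $5(1+6m)$ reciprocals of positive integers. Lemma 1.2 gives $\ve\ge c$.

\smallskip
{\it Large rank.} We show that
$$
\ve\ge n^{-C\log n}, \eqno(2.5)
$$
which implies (a). Put $j_1=200b+1$ and $j_2=10j_1$. We may assume $\ve\le n^{-2j_2}$, and we claim that then every wild inertia group is flat. Granting this, Lemma 2.3(a) shows that each $s_y$ has denominator at most $n^{2b}$. Then (2.5) follows from (2.4) and Lemma 1.2.

Let $I$ be an inertia group with wild part $P$. We prove that $I^v$ is flat for all $v>0$, by descending through the breaks. Let $v'>0$ be a break, and suppose that the next group $\Phi=I^{v'+}$ of the filtration is flat. By Lemma 2.3(b), $P/\Phi$ acts faithfully on the $I$-module $U=M_{2b+2}^\Phi$. In particular $v'$ is a slope of $U$. Let $v''\geq0$ be the largest slope of $\End(U)$ below $v'$. By Hasse--Arf,
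$$
v'-v''\ge(\dim U)^{-3}\ge n^{-12b-12}.
$$
The group $I^{v'}/\Phi$ is central in $P/\Phi$ ([Se], Chapter IV, \S2). For $v''<v\le v'$ the algebra $\End(U)^{I^v}=\End(U)^{I^{v'}}$ therefore contains the image of $P$. So $I^v/\Phi$ is abelian for all these $v$.

The integrand in (2.1) is nonnegative by Lemma 2.2, and the right side is at most $3n^{-1.9j}$ for $j=j_1,j_2$. Hence there is a $v\in(v'',v']$ such that $H=I^v$ satisfies
$$
a_j(H)-\frac1{|H|}\le9\,n^{12b+12-1.9j}\le n^{-1.8j}\qquad\mbox{for } j=j_1 \mbox{ and } j=j_2.
$$
For $j=j_1$, Lemma 2.3(c) gives $|H|^{-1}\ge n^{-j_1-2b-1}-n^{-1.8j_1}\ge n^{-2j_1}$. For $j=j_2$ and $1\ne\sigma\in H$ we then get
$$\vp(\sigma)^{j_2}\le|H|\,n^{-1.8j_2}\le n^{-1.6j_2}.$$
So $H$ is flat, and so is its subgroup $I^{v'}$. This proves the claim.

\smallskip
(b) By (2.5) there is a $j\le C\log n$ with $2n^{-1.9j}\le\ve/n$. For this $j$ we have $(1-9\delta)^{2j}\ge1-C/\log n$. Apply the first inequality of Lemma 2.2 if $s(H)=1$ and the second if $s(H)\ge2$. In both cases
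$$
a_j(H)-\frac1{|H|}\ \ge\ \Bigl(1-\frac C{\log n}\Bigr)\frac{s(H)-1}{|H|}.
$$
Now integrate, and use (2.1) on the left and (1.2) on the right. \eop

\head{3. Characters of primitive groups}
This section is purely group theoretic, and $|S|$ is assumed to be large. Let $m$ be the least degree of a nontrivial projective complex representation of $S$. For an element or an automorphism $\alpha$ of $S$ put
$$
\lambda(\alpha)=\frac{\log\,[S:C_S(\alpha)]}{\log|S|}.
$$
We use the following known facts.
\begin{itemize}
\item[(F1)] Every proper subgroup of $S$ has index $>m$. One has $\log m\ge c\sqrt{\log|S|}$, and $m\ge|S|^c$ in small rank [LaS]. The group $S$ has at most $m^C$ conjugacy classes [FG], and $|\Out S|\le C\log|S|$ [KL]. In particular $S$ has elements with $\lambda\ge c$.
\item[(F2)] If $\theta$ is a nontrivial irreducible character of a quasisimple cover of $S$, then $|\theta(x)|/\theta(1)\le m^{-c\lambda(x)}$ for $x\in S$ ([LT], Theorem A). Note that $|\theta|$ is a function on $S$.
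\item[(F3)] If $1\ne x\in S$, every element of $S$ is a product of at most $C/\lambda(x)$ conjugates of $x$ [LiS]. As $S$ is generated by two elements, it is generated by at most $C/\lambda(x)$ conjugates of $x$.
\end{itemize}
We write $[\alpha,x]=\alpha^{-1}x\alpha x^{-1}$.

\stat{Lemma 3.1}{Let $1\ne\alpha\in\Aut S$. Then $\lambda([\alpha,x])\ge c\lambda(\alpha)$ for some $x\in S$. For $\theta$ as in {\rm (F2)}, the mean of $|\theta([\alpha,x])|/\theta(1)$ over $x\in S$ is at most $m^{-c\lambda(\alpha)}$.}

\pf The commutator takes $\tau=[S:C_S(\alpha)]>m$ values, equally often. For a small absolute $\kappa>0$, at most $\sqrt\tau$ elements of $S$ have class size $\le\tau^\kappa$. Indeed, if $\tau^\kappa\leq m$ only the identity does, and otherwise their number is at most $m^C\tau^\kappa\le\tau^{(C+1)\kappa}$. This gives the first assertion.

By (F2) the mean is at most $\tau^{-1/2}+z$, where $z=m^{-c\kappa\lambda(\alpha)}$. By (F1), $\lambda(\alpha)\log m\ge(\log m)^2/\log|S|\ge c$, so $z$ is bounded away from 1. For $\kappa$ small we also have $\tau^{-1/4}\le z$. Hence the mean is at most $(1+m^{-1/4})z\le\sqrt z$. \eop

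\stat{Lemma 3.2}{If $\alpha\in\Aut S$ is not small, then $\lambda(\alpha)\ge\lambda_0:=c\,(\log\log|S|)^{-2}$.}

\pf In small rank this follows from (F1). In large rank let $M$ be the natural module over its finite field $\F_q$, and $\hat S\subset\SL(M)$ the classical group covering $S$. The automorphism $\alpha$ is induced by a semilinear bijection $M\to M$ or, if $S$ is a linear group, possibly $M\to M^*$ [KL]. We denote it again by $\alpha$.

In the first case take a maximal family $x_1,\dots,x_i$ such that the vectors $x_1,\alpha x_1,\dots,x_i,\alpha x_i$ are linearly independent. Let $L$ be their span, and suppose $i<n/4$. On a complement $L'\simeq M/L$ of $L$, the map $\alpha$ induces a semilinear endomorphism. It is nonzero because $\dim L'>\dim L$. By maximality every vector is an eigenvector of it. So $\alpha$ is linear and this endomorphism is a scalar $z$, whence $\rk(\alpha-z)\le4i$. As $\alpha$ is not small, we conclude that in any case $i\ge\delta n/4$. Omitting vectors, we may assume $\delta n/20\le i\le n/10$. In the second case take any $i=\lfloor n/10\rfloor$ independent vectors.

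The $\hat S$-orbit of $(x_1,\dots,x_i,\alpha x_1,\dots,\alpha x_i)$ has at least $c\,q^{2in-i(2i+1)}\ge q^{3in/2}$ elements. In the first case this follows from Witt's lemma (see [LT], Lemma 2.2). In the second case the stabilizer of the $x$'s moves the restrictions of the $\alpha x$'s to a fixed complement onto all independent $i$-tuples, which gives the same bound.

If $g\in\hat S$ commutes with $\alpha$ up to a scalar, then the image of the tuple under $g$ is determined by $gx_1,\dots,gx_i$ and that scalar. So the orbit under the preimage of $C_S(\alpha)$ has at most $q^{in+1}$ elements. Therefore $[S:C_S(\alpha)]\ge q^{in/4}\ge|S|^{\delta/80}$. \eop

Let $G$ be a finite group with a chief factor $\Sigma=S_1\times\dots\times S_t$, where $S_i\simeq S$, and put $N=\log|\Sigma|$. For $\sigma\in G$ let $\lambda_i(\sigma)=\lambda(\sigma|_{S_i})$ if $\sigma$ normalizes $S_i$, and $\lambda_i(\sigma)=1$ otherwise. Let $\bar\lambda(\sigma)$ be the mean of the $\lambda_i(\sigma)$. We say that a real class function $\psi\le1$ with $\psi(1)=1$ {\it decays along} $\Sigma$ if
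$$
\psi(\sigma)\le\min\Bigl(c_0,\ \exp\bigl(-c_1\bar\lambda(\sigma)^2N^{1/3}\bigr)\Bigr)\qquad\mbox{whenever }\bar\lambda(\sigma)>0. \eqno(3.1)
$$
Here $0<c_0<1$ and $c_1>0$ are the absolute constants supplied by the next two proofs. They do not depend on $n_0$.

\stat{Lemma 3.3}{Suppose $G$ acts on a finite vector space $E$ over a prime field, and $\Sigma$ is a chief factor of its image in $\GL(E)$. Then $N\le2(\log|E|)^2$. Every real class function $\psi$ with $\psi(1)=1$ and $\psi(\sigma)\le|[E,\sigma]|^{-1/2}$ for all $\sigma$ decays along $\Sigma$.}

\pf The first assertion holds because $\log|\GL(E)|\le2(\log|E|)^2$. We may assume $G\subset\GL(E)$. Let $\lambda=\bar\lambda(\sigma)>0$. Then $\psi(\sigma)\le2^{-1/2}$.

At least $\lambda t/2$ indices have $\lambda_i(\sigma)\ge\lambda/2$. On each cycle of $\sigma$ on the factors, all but one of the coordinates of $[\sigma,g]$, $g\in\Sigma$, can be prescribed. Together with Lemma 3.1 this gives a commutator $x=[\sigma,g]$ with $\lambda(x_i)\ge c\lambda$ for $t'\ge\lambda t/4$ indices $i$.

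For each of these indices choose by (F3) a tuple of conjugates of $x_i$ generating $S_i$, all tuples being of the same length $\le C/\lambda$. Append $\lceil\log_2t\rceil$ further conjugates in such a way that no two of the tuples correspond under an isomorphism. This can be done successively, since there are at least $t$ choices and each earlier tuple excludes at most one. By Hall's lemma [H] we obtain $j\le C(\log N)/\lambda$ conjugates of $x$ generating a subgroup of $\Sigma$ which maps onto $S^{t'}$.

Lift them to conjugates of $[\sigma,\hat g]$ in $G$, where $\hat g$ lifts $g$, and let $H$ be the group they generate. The space $E'=[E,H]$ has order at most $|[E,\sigma]|^{2j}$. The kernel of $H\to\GL(E')$ is abelian, as it acts trivially on $E'$ and on $E/E'$. Hence $|S|^{t'}\le|\GL(E')|$, and so
$$
\lambda N/4\le8j^2\bigl(\log|[E,\sigma]|\bigr)^2 .
$$
Thus $\log|[E,\sigma]|\ge c\lambda^{3/2}N^{1/2}/\log N$, which implies (3.1). \eop

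To cover infinite monodromy as well, we admit compact Lie groups. We say that $S$ {\it occurs} in such a group $K$ if it is a composition factor of $K/K^\circ$. Let $L$ be a closed normal subgroup of $K$. If $S$ occurs in $K$, it occurs in $L$ or in $K/L$. If it occurs in $L$, it occurs in $K$, because $(L\cap K^\circ)/L^\circ$ is abelian. Consequently, if $S$ occurs in a subdirect product, it occurs in one of the factors.

\stat{Proposition 3.4}{Let $G$, $D$ and $\psi$ be given in one of the following ways.
\begin{itemize}
\item[(i)] $K$ is a closed, irreducible and primitive subgroup of $U(D)$, $G=K/K^\circ$, and $\psi(\sigma)$ is the maximum of $|\mathrm{tr}|/D$ on the component $\sigma$.
\item[(ii)] $G$ is a doubly transitive permutation group of degree $D+1$, and $\psi(\sigma)=(\mathrm{fix}(\sigma)-1)/D$.
\end{itemize}
If $S$ is a composition factor of $G$, then $\psi$ decays along some chief factor $\Sigma\simeq S^t$, and $N\le C(\log D)^2$.}

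\pf Let $\sigma$ be a unitary matrix of size $D$ and $B\subset U(D)$ a closed subgroup. The Cauchy--Schwarz inequality, applied to the mean of the $B$-conjugates of $\sigma$, gives
$$
\Bigl|\frac{\mathrm{tr}\,\sigma}D\Bigr|^2\le\int_B\frac{\mathrm{tr}\,[\sigma,x]}D\,dx. \eqno(3.2)
$$

(i) By primitivity every closed normal subgroup of $K$ acts isotypically. So abelian normal subgroups lie in the group $Z$ of scalars of $K$. Consider the minimal nontrivial closed normal subgroups $B/Z$ of $K/Z$. No $B$ is abelian, so their common centralizer contains none of them and equals $Z$. The elements acting trivially on all $B/Z$ therefore form a metabelian group. Hence $S$ occurs in the image of $K$ in $\Aut(B/Z)$ for some $B$. On $B$ the normalized trace is $\theta/\theta(1)$ for a faithful irreducible character $\theta$. The group $B/Z$ is not a torus, since $B^\circ$ would then be abelian and not scalar. This leaves two possibilities.

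Suppose $E=B/Z$ is finite and elementary abelian. Since $Z$ is the centre of $B$, the character $\theta$ vanishes outside $Z$, and $|E|=\theta(1)^2\le D^2$. By (3.2), $\psi(\sigma)^2\le|[E,\sigma]|^{-1}$. So Lemma 3.3 applies.

Suppose $B/Z=T^u$, where $T$ is nonabelian simple, either finite or connected. Then $|\theta(x)|=\prod|\theta_i(x_i)|$ with irreducible projective characters $\theta_i$ of $T$ of degree $\ge2$. The mean of $|\theta_i|$ over $T$ is at most 1. For random $x$, the coordinates of $[\sigma,x]$ belonging to different cycles of $\sigma$ are independent. Within a cycle, all coordinates but one are independent and uniformly distributed. So by (3.2) the permutation module $E=\F_2^u$ satisfies $\psi(\sigma)^2\le|[E,\sigma]|^{-1}$. Moreover $|E|\le D$.

If $T\not\simeq S$, then $S$ is a composition factor of the group of permutations of the $u$ factors, because $\Out T$ is solvable. Again Lemma 3.3 applies. If $T\simeq S$, take $\Sigma=B/Z$, viewed in the image of $G$ in $\Aut(B/Z)$. Now $\theta_i(1)\ge m$, so $\log D\ge t\log m\ge c\sqrt N$. Using Lemma 3.1 for the factors normalized by $\sigma$, we get from (3.2)
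$$
\psi(\sigma)^2\le m^{-c\sum_i\lambda_i(\sigma)}\le\exp\bigl(-c\bar\lambda(\sigma)\sqrt N\bigr).
$$
If $\bar\lambda(\sigma)>0$, the middle term is bounded away from 1 by (F1). This proves (3.1).

(ii) By Burnside's theorem $G$ is affine or almost simple. In the affine case let $E$ be the group of translations. Then $|E|=D+1$ and $\psi(\sigma)\le\mathrm{fix}(\sigma)/|E|\le|[E,\sigma]|^{-1}$, so Lemma 3.3 applies. In the almost simple case the socle is $S$. It is transitive, so on $S$ the character $\mathrm{fix}-1$ is a sum of nontrivial irreducible characters. In particular $D\ge m$, and (3.2) with $B=S$ and Lemma 3.1 give (3.1) as before. \eop

\head{4. The factors of the Jacobian}
We return to a finite group $G$ acting faithfully on $X$.

\stat{Proposition 4.1}{Suppose $|S|$ is large and $\psi$ decays along a chief factor $\Sigma\simeq S^t$ of $G$. Then $h(\psi)\ge\exp(-C(\log N)^2)$.}

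\pf Define $\gamma\in(0,1)$ by $(1-\gamma)^2=c_0$. We take $n_0$ so large that the term $C/\log n$ in Theorem 2.1(b) is at most $\gamma/2$.

Let $G_1$ consist of the elements of $G$ which normalize $S_1$ and induce on it an element of $\PGL(M)$ in large rank, an inner automorphism in small rank. Its index $e$ is at most $t\,|\Out S|\le CN$. Let $A=G_1/G_2$ be its image in $\Aut S_1$. Theorem 2.1 applies to the action of $A$ on $X/G_2$. Write $\ve_A$ for the number $\ve$ of this action.

Let $f$ and $f_0$ be the characteristic functions on $A$ of the set of small elements and of $\{1\}$. By (1.1) and Theorem 2.1(b), $h(f_0)=\ve_A$ and $h(f)\ge-\gamma\ve_A/2$. Inflate these functions to $G_1$, induce to $G$ and divide by $e$. We obtain nonnegative class functions $F$ and $F_0$ with
$$
h\bigl((1-\gamma)F+\gamma F_0\bigr)\ge\frac{\gamma\ve_A}{2e}\ge\exp\bigl(-C(\log N)^2\bigr). \eqno(4.1)
$$
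The value $F(\sigma)$ is the proportion of conjugates of $\sigma$ which normalize $S_1$ and induce a small automorphism of it. By Lemma 3.2,
$$F(\sigma)\ge1-\bar\lambda(\sigma)/\lambda_0 .$$

If $\bar\lambda(\sigma)=0$, then $F(\sigma)=F_0(\sigma)=1\ge\psi(\sigma)$. If $0<\bar\lambda(\sigma)\le\gamma\lambda_0$, then $\psi(\sigma)\le c_0\le(1-\gamma)F(\sigma)$. If $\bar\lambda(\sigma)>\gamma\lambda_0$, then (3.1) gives $\psi(\sigma)\le\xi:=\exp(-N^{1/4})$. So by (1.1)
$$
h(\psi)\ge h\bigl((1-\gamma)F+\gamma F_0\bigr)-\xi\,w_0,\qquad\mbox{where } w_0=\sum_{\bar\lambda(\sigma)>0}w(\sigma).
$$
The second formula in (1.1) also gives $h(\psi)\ge-2+(1-c_0)w_0$. Hence either $h(\psi)\ge1$ or $w_0\le3/(1-c_0)$. In the latter case $\xi w_0$ is less than half the right side of (4.1), since $N$ is large. \eop

\stat{Theorem 4.2}{There are absolute constants $C_0$, $C$ and $c>0$ with the following property. Let $G$ act faithfully on a curve $X$ in characteristic $p\ge0$, and let $V$ be an irreducible complex representation of $G$, with associated irreducible $\Q$-representation $W$. Suppose $G/\ker V$ has a composition factor $S$ of Lie type in characteristic $\ne p$ with $|S|>C_0$. Then $d(S)\geq\exp(c\sqrt{\log|S|})$ and
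$$
2\dim B_W\ge\mu(V)\ge\Psi(d(S)),\qquad\mbox{where }\Psi(D)=D\exp\bigl(-C(\log\log D)^2\bigr).
$$
If $V$ is primitive, then $\mu(V)\ge\Psi(\dim V)$.}

\pf Replacing $X$ by $X/\ker V$, we may assume that $V$ is faithful. Put $D=\dim V$. Suppose first that $V$ is primitive, or that it is the nontrivial constituent of a doubly transitive permutation representation. Its character $\chi$ satisfies $\mathrm{Re}\,\chi\le D\psi$, with $\psi$ as in Proposition 3.4. So Proposition 4.1 and the bound $N\le C(\log D)^2$ give
$$
\mu(V)\ge D\,h(\psi)\ge\Psi(D). \eqno(4.2)
$$

Suppose next that $V$ is imprimitive. Then $V=\Ind_H^GU$ for a maximal subgroup $H$ and a nontrivial irreducible $U$. Let $L$ be the kernel of the action on $G/H$. It is a subdirect product of copies of a normal subgroup of $H/\ker U$. So $S$ is a composition factor of $H/\ker U$ or of $G/L$. Write
$$\Ind_H^G1=1\oplus V_1\oplus\dots\oplus V_s$$
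with $V_i$ irreducible. Every nontrivial normal subgroup of $G/L$ is transitive on $G/H$, so each $V_i$ is a faithful representation of $G/L$. The degrees of $U$ and of the $V_i$ are less than $D$.

This shows in particular that a linear group of degree $d(S)$ with composition factor $S$, which is necessarily irreducible, is primitive. Proposition 3.4 then gives the lower bound for $d(S)$. So we may assume that $\Psi$ is increasing on $[d(S),\infty)$ and that $\mu_0:=\Psi(d(S))-2\ge2$.

We prove $\mu(V)\ge\mu_0$ by induction on $D$. By (4.2) we may assume $V=\Ind_H^GU$ as above, and then $\mu(V)=\mu(U)$. If $S$ is a composition factor of $H/\ker U$, the induction hypothesis applies to $U$. Otherwise it applies to all the $V_i$. We have
$$
2g_{X/H}-2=h(\Ind_H^G1)\ge-2+\sum_{i=1}^s\mu(V_i).
$$
If $s\ge2$, the right side is at least $2\mu_0-2\ge\mu_0$. If $s=1$, the action on $G/H$ is doubly transitive, and the right side is at least $\mu_0$ by (4.2). Finally (1.1), applied to $H$, gives $\mu(U)\ge(2g_{X/H}-2)\dim U\ge\mu_0$. Enlarging $C$ removes the term $-2$. \eop

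\stat{Corollary 4.3}{Let $Y'\to Y$ be a separable covering of curves whose monodromy group has a composition factor $S$ as in Theorem 4.2. Then its Prym variety has dimension $g_{Y'}-g_Y\ge\frac12\Psi(d(S))$. Hence for each $g$ there is a finite set of simple groups, independent of $p$, which contains all nonabelian composition factors of monodromy groups of coverings with $g_{Y'}\le g$, except for alternating groups and groups of Lie type in characteristic $p$.}

\pf Let $X\to Y$ be the Galois closure and $Y'=X/H$. Then $2g_{Y'}-2g_Y$ is the sum of $\mu(V)$ over the nontrivial irreducible summands $V$ of the faithful representation $\Ind_H^G1$. For one of them, $S$ is a composition factor of $G/\ker V$. \eop

For $p=0$ the last assertion is the theorem of [FM]. For $p>0$ it is the conjecture of [G]. We now drop the assumption that the monodromy is finite.

\stat{Theorem 4.4}{Let $\cF$ be an irreducible lisse $\overline\Q_\ell$-sheaf on a dense open subset $\iota:Y^\circ\to Y$, and let $\mathbf G$ be the Zariski closure of its monodromy group. Suppose $\mathbf G/\mathbf G^\circ$ has a composition factor $S$ as in Theorem 4.2. Then, after enlarging the constants,
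$$
\dim H^1(Y,\iota_*\cF)\ge\Psi(d(S)).
$$
If $\cF$ is primitive, the dimension is at least $\Psi(\rk\cF)$.}

\pf Let $V$ be the stalk and $D=\dim V$. The group $\mathbf G$ is reductive. A maximal compact subgroup $K\subset\mathbf G(\C)$ is Zariski dense and has the same group of components $G$. Let $X\to Y$ be the corresponding $G$-covering. Some finite subgroup of $\mathbf G$ meets all components ([BS], Lemme 5.11), so $D\ge d(S)$. As $\cF$ is irreducible and nontrivial, the Grothendieck--Ogg--Shafarevich formula reads
$$
\dim H^1(Y,\iota_*\cF)=(2g_Y-2)D+\int\bigl(D-\dim V^H\bigr), \eqno(4.3)
$$
where $H$ now runs through the ramification groups in $\pi_1(Y^\circ)$.

Suppose $V$ is primitive, and define $\psi$ as in Proposition 3.4(i). Let $\bar H$ be the image of $H$ in $G$. Let $L$ be a maximal compact subgroup of the Zariski closure of the image of $H$ in $\mathbf G(\C)$. Then $L$ maps onto $\bar H$ and is conjugate to a subgroup of $K$. Therefore
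$$
\dim V^H\le\dim V^L=\int_L\mathrm{tr}(x)\,dx\le\frac D{|\bar H|}\sum_{\sigma\in\bar H}\psi(\sigma).
$$
By (1.1) and (1.2) the right side of (4.3) is at least $D\,h(\psi)$. This is at least $\Psi(D)$ by Propositions 3.4 and 4.1.

If $V$ is imprimitive, then $\cF$ is the direct image of an irreducible sheaf $\cF'$ of smaller rank under a separable covering $Y'\to Y$, and $\cF'$ has the same $H^1$. By the remarks before Proposition 3.4, $S$ is a composition factor of the group of components belonging to $\cF'$, or of the monodromy group of $Y'\to Y$. In the first case we use induction on $D$. In the second case (4.3) for $\cF'$ and Corollary 4.3 give $\dim H^1\ge2g_{Y'}-2\ge\Psi(d(S))-2$. So this last bound holds in all cases, and we enlarge $C$ as before. \eop

\head{5. Examples}
{\bf 5.1. The symmetric groups.} Let $X$ be the Galois closure of a general complex rational function of degree $n$. Then $G$ is the symmetric group of degree $n$. The factor belonging to the standard representation is isogenous to the Prym variety of $\mathbb P^1\to\mathbb P^1$, so it is zero. Alternating composition factors must therefore be allowed.

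\medskip\noindent
{\bf 5.2. The groups $\PSL_2$.} In characteristic $p$ the group $\PSL_2(p^a)$ acts on $\mathbb P^1$, and all factors vanish. So the hypothesis $r\ne p$ is necessary.

Over $\C$, let $S=\PSL_2(r)$ act on the modular curve $X(r)$, where $r\ge7$ is prime. The quotient is $\mathbb P^1$ and there are three branch points, so $\mu(V)\le\dim V$ for all $V$. The group $S$ has a faithful irreducible representation of degree at most $(r+1)/2$, while $d(S)\ge(r-1)/2$ by [FT]. Hence the bound $\mu(V)\ge d(S)^{1-o(1)}$ has the best possible exponent.

\medskip\noindent
{\bf 5.3. Hypergeometric sheaves.} An irreducible hypergeometric sheaf has Euler characteristic $-1$ on $\mathbb G_m$, so $\dim H^1(\mathbb P^1,\iota_*\cF)\le1$. By Theorem 4.4, only finitely many groups of Lie type in characteristic $\ne p$ can be composition factors of the group of components of its monodromy group. This needs no hypothesis of finiteness or primitivity. For finite almost quasisimple monodromy much more precise results are given in [KT].

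\begin{center}
{\bf References}
\end{center}
\begin{itemize}
\item[{[BS]}] Borel, A., Serre, J.-P.: Th\'eor\`emes de finitude en cohomologie galoisienne, Comment. Math. Helv. 39 (1964), 111--164.
\item[{[CT]}] Cadoret, A., Tamagawa, A.: Genus of abstract modular curves with level-$\ell$ structures, J. reine angew. Math. 752 (2019), 25--61.
\item[{[CW]}] Chevalley, C., Weil, A.: \"Uber das Verhalten der Integrale erster Gattung bei Automorphismen des Funktionenk\"orpers, Hamb. Abh. 10 (1934), 358--361.
\item[{[ES]}] Ekedahl, T., Serre, J.-P.: Exemples de courbes alg\'ebriques \`a jacobienne compl\`etement d\'ecomposable, C. R. Acad. Sci. Paris 317 (1993), 509--513.
\item[{[FT]}] Feit, W., Thompson, J. G.: On groups which have a faithful representation of degree less than $(p-1)/2$, Pacific J. Math. 11 (1961), 1257--1262.
\item[{[FM]}] Frohardt, D., Magaard, K.: Composition factors of monodromy groups, Ann. of Math. 154 (2001), 327--345.
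\item[{[FG]}] Fulman, J., Guralnick, R.: Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements, Trans. Amer. Math. Soc. 364 (2012), 3023--3070.
\item[{[G]}] Guralnick, R.: Monodromy groups of coverings of curves, in: Galois Groups and Fundamental Groups, MSRI Publ. 41 (2003), 1--46.
\item[{[GT]}] Guralnick, R., Thompson, J. G.: Finite groups of genus zero, J. Algebra 131 (1990), 303--341.
\item[{[H]}] Hall, P.: The Eulerian functions of a group, Quart. J. Math. 7 (1936), 134--151.
\item[{[K]}] Katz, N. M.: Gauss Sums, Kloosterman Sums, and Monodromy Groups, Ann. of Math. Studies 116 (1988).
\item[{[KT]}] Katz, N. M., Tiep, P. H.: Monodromy groups of Kloosterman and hypergeometric sheaves, Geom. Funct. Anal. 31 (2021), 562--662; arXiv:2005.09051.
\item[{[KL]}] Kleidman, P., Liebeck, M.: The Subgroup Structure of the Finite Classical Groups, Cambridge Univ. Press (1990).
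\item[{[LaS]}] Landazuri, V., Seitz, G. M.: On the minimal degrees of projective representations of the finite Chevalley groups, J. Algebra 32 (1974), 418--443.
\item[{[LR]}] Lange, H., Recillas, S.: Abelian varieties with group action, J. reine angew. Math. 575 (2004), 135--155.
\item[{[LT]}] Larsen, M., Tiep, P. H.: Uniform character bounds for finite classical groups, Ann. of Math. 200 (2024), 1--70; arXiv:2403.09046.
\item[{[LiS]}] Liebeck, M. W., Shalev, A.: Diameters of finite simple groups: sharp bounds and applications, Ann. of Math. 154 (2001), 383--406.
\item[{[Ra]}] Raynaud, M.: Caract\'eristique d'Euler--Poincar\'e d'un faisceau et cohomologie des vari\'et\'es ab\'eliennes, S\'em. Bourbaki, exp. 286 (1965).
\item[{[Ro]}] Rojas, A. M.: Group actions on Jacobian varieties, Rev. Mat. Iberoam. 23 (2007), 397--420.
\item[{[Sc]}] Scott, L. L.: Matrices and cohomology, Ann. of Math. 105 (1977), 473--492.
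\item[{[Se]}] Serre, J.-P.: Corps locaux, Hermann (1962).
\end{itemize}
\end{document}
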